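\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{exa}{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ct}{\mathcal{C}_{\rm tot}}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title[Plateau's Laws for Surfaces Spanning Graphs]{Plateau's Laws for Stationary Surfaces Spanning Graphs of Total Curvature at Most $4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be an integral $2$-varifold in $\R^n$ which is strongly stationary with respect to a graph $\Gamma$. We prove that if the total curvature of $\Gamma$, in the sense of Gulliver and Yamada, is at most $4\pi$, then away from $\Gamma$ the only singularities of $\Sigma$ are triple curves and tetrahedral points, unless $\Sigma$ lies in a cone of density two. No minimizing property or initial regularity is assumed, the codimension is arbitrary, and $4\pi$ is sharp. The proof rests on a sharp inequality: a stationary two-dimensional integral cone which spans $m$ dimensions has density at least $m/2$. Below $4\pi$ we show that the number of tetrahedral points is finite, but can be arbitrarily large. The regularity theorem is also extended to manifolds with curvature bounded above.
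\end{abstract}

\maketitle

\section{Introduction}

Plateau observed that the sheets of a soap film meet in threes along curves, and that these curves meet in fours at isolated points, always at equal angles. Taylor \cite{T} proved these laws for area-minimizing sets in $\R^3$. They fail for surfaces which are merely stationary, and in higher codimension they fail even for minimizers, as branched holomorphic curves show. One may still hope to recover them from the shape of the wire. The model is the theorem of Ekholm, White and Wienholtz \cite{EWW} that a branched minimal surface is embedded when its boundary is a Jordan curve of total curvature at most $4\pi$. In this paper we show that the same constant governs Plateau's laws when the wire is a graph.

By a {\em graph} $\Gamma\subset\R^n$ we mean a finite embedded graph, not necessarily connected, with vertices of valence at least two, whose edges are $C^2$ in the interior and $C^1$ up to their endpoints. Let $T_1,\dots,T_d$ be the unit tangents pointing into the edges at a vertex $q$, and let $\vec k$ be the curvature vector of the edges. Gulliver and Yamada \cite{GY1} define
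\[
\tc(q)=\max_{|e|=1}\sum_{\ell=1}^d\Big(\frac\pi2-\angle(T_\ell,e)\Big),\qquad
\Ct(\Gamma)=\int_\Gamma|\vec k|\,ds+\sum_q\tc(q).
\]
We always assume that $\Ct(\Gamma)$ is finite.

A {\em strongly stationary surface} with respect to $\Gamma$ will be any compactly supported integral $2$-varifold $\Sigma$, with area measure $\mu$, such that
\begin{equation}\label{ss}
\int\dv_\Sigma X\,d\mu=\int_\Gamma\langle X,\nu\rangle\,ds
\end{equation}
for all smooth vector fields $X$, where $\nu$ is a measurable field normal to $\Gamma$ with $|\nu|\le1$. Equivalently, the first variation satisfies $|\delta\Sigma(X)|\le\int_\Gamma|X^\perp|\,ds$; see \cite[\S7]{EWW}. We also write $\Sigma$ for the support of $\mu$. The {\em density} is $\Theta_\Sigma(p)=\lim_{r\to0}\mu(B_r(p))/\pi r^2$.

A {\em book with $m$ pages} is a stationary cone which is the sum of $m$ half-planes, repetitions allowed, with a common edge. The {\em Y cone} is the book with three pages. The {\em T cone} is the cone from the center of a regular tetrahedron over its edges. Their densities at the vertex are
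\[
C_Y=\frac32,\qquad C_T=\frac3\pi\arccos\Big(-\frac13\Big)=1.8245\dots.
\]
We say that $\Sigma$ {\em obeys Plateau's laws} at $p$ if, near $p$, it has multiplicity one and is a $C^{1,\alpha}$ perturbation of a plane, a Y cone or a T cone centered at $p$. Thus it consists of one, three or six sheets, joined in the pattern of the cone and at the same angles. In the last two cases $p$ is a {\em Y point} or a {\em T point}.

Gulliver and Yamada proved that $2\pi\Theta_\Sigma\le\Ct(\Gamma)$ for surfaces which are known in advance to be finite unions of smooth sheets. They drew two consequences. If $\Ct(\Gamma)\le3\pi$, then $\Sigma$ is embedded or lies in a Y cone. If $\Ct(\Gamma)\le2\pi C_T\approx3.649\pi$, and if moreover $n=3$ and $\Sigma$ is $(\mathbf M,0,\delta)$-minimizing, then $\Sigma$ has only Y points as singularities or lies in a T cone. Gulliver, Park, Pyo and Seo \cite{GPPS} treat Riemannian manifolds with the same hypotheses and thresholds. For varifolds bounded by a Jordan curve, smoothness below $3\pi$ is due to \cite[Theorem 7.1]{EWW}.

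Our main result removes the initial regularity, the minimizing hypothesis and the restriction on $n$, and extends the range to $4\pi$.

\medskip\noindent{\bf Theorem \ref{main}:} {\it Let $\Sigma$ be strongly stationary with respect to a graph $\Gamma\subset\R^n$ with $\Ct(\Gamma)\le4\pi$. Then $\Sigma$ obeys Plateau's laws at every point of $\Sigma\setminus\Gamma$, unless $\Ct(\Gamma)=4\pi$ and $\Sigma$ lies in two planes through a point or in a book with four pages. If $\Ct(\Gamma)\le2\pi C_T$, there is no T point unless $\Sigma$ lies in a T cone. If $\Ct(\Gamma)\le3\pi$, there is no singular point unless $\Sigma$ lies in a Y cone.}
\medskip

All three constants are sharp. The extension of the density estimate to varifolds (Theorem \ref{dens}) follows the method of \cite{EWW} and \cite{GY1}. The real obstacle is that stationary cones have been classified only in $\R^3$. We overcome it with an inequality which holds at every density.

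\medskip\noindent{\bf Theorems \ref{dim} and \ref{class}:} {\it A stationary two-dimensional integral cone which spans $m$ dimensions has density at least $m/2$. In every $\R^n$, the only such cones of density less than two are the plane, the Y cone and the T cone.}
\medskip

In particular T is the polyhedral cone of least density in every codimension. This answers a question of Colombo, Edelen and Spolaor \cite[\S2.2]{CES}. Earlier, David \cite{Da} had obtained an unspecified density gap above $C_Y$ for minimizing cones in $\R^n$, and Matinpour \cite[Lemma 3.4]{Ma} has treated cones assumed to have tetrahedral combinatorics. Once the cones are known, we can apply the regularity theorems of Allard \cite{Al}, Simon \cite{Si2} and \cite{CES}.

By Theorem \ref{class} and monotonicity, a complete stationary surface which has a T point, and density less than two at infinity, is the T cone. This suggests that $\Ct(\Gamma)<4\pi$ should allow at most one T point. That is false, and finiteness is the best one can say.

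\medskip\noindent{\bf Theorems \ref{finite} and \ref{many}:} {\it If $\Ct(\Gamma)<4\pi$, then $\Sigma$ has only finitely many T points. For every $k$ there is a graph in $\R^3$ with $\Ct(\Gamma)<4\pi$ which bounds a strongly stationary surface having at least $k$ T points.}
\medskip

We also determine the tangent cones along the edges of $\Gamma$ (Proposition \ref{bdry}). We do not prove regularity of $\Sigma$ up to $\Gamma$, and we do not treat non-integer multiplicities, which the $3\pi$ theorem of \cite{EWW} allows. Section \ref{riem} deals with curved ambient spaces.

\section{Density of Strongly Stationary Surfaces}

Fix $p\in\R^n$ and put $\rho(x)=|x-p|$. Along $\Gamma$, a prime denotes differentiation with respect to arc length. The length element of the radial projection of $\Gamma\setminus\{p\}$ to the unit sphere about $p$ is
\[
d\omega_p=\rho^{-1}\sqrt{1-\rho'^2}\,ds.
\]
The following lemma is a one-variable form of the Gauss--Bonnet argument of \cite{GY1}.

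\begin{lem}\label{arc}
Let $c$ be a closed subarc of an edge, with $p\notin c$. Let $\beta_0,\beta_1$ be the angles at its endpoints between the inward tangent and the direction to $p$. Then
\[
\Big|\omega_p(c)-\Big(\frac\pi2-\beta_0\Big)-\Big(\frac\pi2-\beta_1\Big)\Big|\le\int_c|\vec k|\,ds.
\]
\end{lem}

\begin{proof}
We have $\rho''=(1-\rho'^2)/\rho+\langle\nabla\rho,\vec k\rangle$, and the last term is at most $|\vec k|\sqrt{1-\rho'^2}$ in absolute value. Hence for $0<\lambda<1$,
\[
\bigg|\big(\arcsin(\lambda\rho')\big)'-\frac{\lambda(1-\rho'^2)}{\rho\sqrt{1-\lambda^2\rho'^2}}\bigg|\le|\vec k|.
\]
Integrate and let $\lambda\to1$. The value of $\arcsin\rho'$ is $\pi/2-\beta_1$ at the final point and $\beta_0-\pi/2$ at the initial point.
\end{proof}

When convenient, we regard an interior point of an edge as a vertex of valence two, with $\tc=0$.

\begin{thm}\label{dens}
Let $\Sigma$ be strongly stationary with respect to $\Gamma$. The density of $\Sigma$ exists everywhere. If $p\notin\Gamma$, then
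\[
2\pi\Theta_\Sigma(p)\le\omega_p(\Gamma)\le\Ct(\Gamma),
\]
and $2\pi\Theta_\Sigma(p)=\Ct(\Gamma)$ implies that $\Sigma$ lies in its tangent cone at $p$. If $p\in\Gamma$ has valence $d$, then $2\pi\Theta_\Sigma(p)\le\Ct(\Gamma)-\tc(p)-d\pi/2$.
\end{thm}

\begin{proof}
For $p\notin\Gamma$, summing Lemma \ref{arc} over the edges gives $\omega_p(\Gamma)\le\Ct(\Gamma)$. For $p\in\Gamma$, remove short arcs at $p$ and let them shrink. The $d$ new angles $\beta$ tend to $\pi$, so $\omega_p(\Gamma)\le\Ct(\Gamma)-\tc(p)-d\pi/2$.

Take $p=0$ and define
\[
E(p,r)=\frac{2\mu(B_r)}{r^2}+\int_{\Gamma\cap B_r}\Big(1-\frac{\rho^2}{r^2}\Big)d\omega_p.
\]
For $0<t<r$ let $\psi=(\max(\rho,t)^{-2}-r^{-2})^+$. After the usual smoothing, \eqref{ss} with $X=\psi x$ reads
\begin{equation}\label{mono}
E(p,r)-E(p,t)=2\int_{B_r\setminus B_t}\frac{|x^\perp|^2}{\rho^4}\,d\mu+\int_\Gamma\psi\,\big(\rho^2d\omega_p-\langle x,\nu\rangle\,ds\big),
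\end{equation}
where $x^\perp$ is the component normal to $\Sigma$. Since $\nu\perp\Gamma$ and $|\nu|\le1$, we have $\langle x,\nu\rangle\,ds\le\rho^2d\omega_p$. So $E(p,r)$ is nondecreasing in $r$. As $\omega_p$ is finite and has no atoms, the density exists and
\begin{equation}\label{E}
2\pi\Theta_\Sigma(p)=E(p,0+)\le E(p,r)\le E(p,\infty)=\omega_p(\Gamma).
\end{equation}

Suppose $p\notin\Gamma$ and equality holds throughout. Then $x^\perp=0$ $\mu$-almost everywhere, and $\langle x,\nu\rangle\ge0$ almost everywhere on $\Gamma$. Let $h\ge0$ be a smooth function on the unit sphere and let $\phi\in C_c^\infty(0,\infty)$. The field $X=\phi(\rho)h(x/\rho)\,x/\rho^2$ gives
\begin{equation}\label{radial}
\int\phi'(\rho)\,\frac h\rho\,d\mu=\int_\Gamma\phi(\rho)\,h\,\frac{\langle x,\nu\rangle}{\rho^2}\,ds.
\end{equation}
Thus the image of $h\rho^{-1}\mu$ under $\rho$ has a nonincreasing density on $(0,\infty)$, which is constant near $0$. The constancy says that $\Sigma$ coincides near $p$ with a cone $C$. If $h$ vanishes on the link of $C$, this density is zero near $0$, and hence everywhere. Therefore $\Sigma\subset C$.
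\end{proof}

\section{Lengths of Geodesic Nets}\label{nets}

Let $C$ be a nonzero stationary two-dimensional integral cone. By Allard and Almgren \cite{AA}, its link is a {\em net} $N$. This means a finite graph embedded in the unit sphere, whose edges $c$ are great circle arcs with multiplicities $\theta_c\in\{1,2,\dots\}$, and which is {\em balanced}: at every vertex the outgoing unit tangents satisfy $\sum\theta_cT_c=0$. We place a vertex on any circle which has none. Then
\[
2\pi\Theta_C(0)=\sum_c\theta_c\,{\rm Length}(c).
\]
We recall a consequence of monotonicity (see \cite{Si1}): $\Theta_C(x)\le\Theta_C(0)$ for $x\ne0$, and equality makes $C$ invariant under translation along $x$, so that $C$ is a book.

We shall count intersections of $N$ with hyperplanes, in the spirit of \cite{Mi} and \cite{GY2}. The tool is the classical device of dividing one solution of a Sturm--Liouville equation by another. Linear functions $f,g$ satisfy $y''+y=0$ along each oriented edge. So the Wronskian $w=fg'-gf'$ is constant on the edge, and $(g/f)'=w/f^2$. At a balanced vertex, with the edges oriented outward,
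\begin{equation}\label{flow}
\sum\theta_cw_c=0.
\end{equation}
This gives a {\em maximum principle}: if $g/f$ has a local extremum at a balanced point where $f\neq0$, then $g$ is a constant multiple of $f$ on all edges through that point. Indeed, the outgoing Wronskians there have a common sign, so they vanish by \eqref{flow}.

Call $f$ {\em admissible} if it vanishes at no vertex. Its zero set $Z$ on $N$ is then finite, and $f'\ne0$ on $Z$.

\begin{lem}\label{zeros}
Let $N$ be a connected net which spans $\R^m$, and let $f$ be admissible. Then $Z$ spans the hyperplane $\ker f$, and
\begin{equation}\label{rel}
\sum_{y\in Z}\theta_y\,|f'(y)|\,y=0,
\end{equation}
where $\theta_y$ is the multiplicity at $y$. In particular $Z$ has at least $m$ points.
\end{lem}

\begin{proof}
Let $g$ be a linear function vanishing on $Z$. On an edge which meets $Z$ we have $w=0$, so $g/f$ is constant there. Hence $g/f$ extends to a continuous function on $N$ which is monotone on each edge. It attains its maximum at a vertex. By the maximum principle and connectedness it is constant. Since $N$ spans $\R^m$, $g$ is a multiple of $f$. Therefore $Z$ spans $\ker f$.

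Now let $g$ be any linear function. By \eqref{flow}, $\theta w$ is a flow on $N$ without sources, so its total flux out of $\{f>0\}$ is zero. The flux through $y\in Z$ is $\theta_y|f'(y)|g(y)$. This proves \eqref{rel}.

As $m\ge2$, the set $Z$ is nonempty. It spans $m-1$ dimensions and is linearly dependent, so it has at least $m$ points.
\end{proof}

\begin{thm}\label{dim}
If a stationary two-dimensional integral cone $C$ spans $m$ dimensions, then $\Theta_C(0)\ge m/2$. If its link is connected and equality holds, then $C$ is a book with $m$ pages.
\end{thm}

\begin{proof}
Each component of the link is a net, so we may assume that $N$ is connected and spans $\R^m$. By Crofton's formula, the average over unit vectors $a$ of the number of zeros of $\langle a,\cdot\rangle$ on $N$ is ${\rm Length}(N)/\pi$. Almost every such function is admissible. Lemma \ref{zeros} gives ${\rm Length}(N)\ge m\pi$, which proves the inequality.

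Suppose equality holds. Then all multiplicities are one. Moreover $\#Z=m$ for every admissible $f$, since this number is locally constant. So \eqref{rel} is the only linear relation among the points of $Z$, and every proper subset of $Z$ is linearly independent.

Call a tangent $T$ at a vertex {\em unpaired} if $-T$ is not a tangent at that vertex. If there are no unpaired tangents, $N$ is a connected union of $m/2$ great circles. Such a union spans at most $m/2+1$ dimensions, so $m=2$ and $C$ is a plane.

Otherwise let $T_1,\dots,T_k$ be the unpaired tangents at a vertex $v$, with $k\geq1$. Note that $\sum T_i=0$. If $-v\in N$, regard it as a vertex. Take a generic $a\perp v$ and, for small $\varepsilon>0$, put $f_\pm=\langle a\pm\varepsilon v,\cdot\rangle$. These two functions have equally many zeros away from $\pm v$. The function $f_+$ has one zero near $v$ for each tangent $T$ at $v$ with $\langle a,T\rangle<0$. It has one zero near $-v$ for each tangent $T$ at $-v$ with $\langle a,T\rangle>0$. For $f_-$ the inequalities are reversed. Both functions have $m$ zeros, so
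\[
\sum_{T\text{ at }v}\sgn\langle a,T\rangle=\sum_{T\text{ at }-v}\sgn\langle a,T\rangle.
\]
Comparing the jumps of the two sides as $a$ varies, we see that $T_1,\dots,T_k$ are also the unpaired tangents at $-v$.

Hence for each $i$ the function $f_+$ has a zero near $v$ or $-v$ on an edge with tangent $T_i$. These $k$ zeros lie in ${\rm span}(v,T_1,\dots,T_k)\cap\ker f_+$, which has dimension at most $k-1$. They are dependent, so $k=m$. Then $\Theta_C(v)\ge m/2=\Theta_C(0)$, and $C$ is a book with $m$ pages.
\end{proof}

\begin{thm}\label{class}
Let $C$ be a nonzero stationary two-dimensional integral cone in $\R^n$. If $\Theta_C(0)<2$, then $C$ is a plane, a Y cone or a T cone, with multiplicity one. If $\Theta_C(0)=2$, then $C$ is a sum of two planes or a book with four pages.
\end{thm}

\begin{proof}
Assume $\Theta_C(0)\le2$. If $\Theta_C(x)\ge2$ for some $x\in N$, then $C$ is a book with four pages. So suppose there is no such point. Then all multiplicities are one. After vertices of valence two are erased, the edges meet in threes at $120^\circ$.

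If $N$ is disconnected, Theorem \ref{dim} shows that it has two components, each a great circle. If $N$ is connected, it spans $m\le4$ dimensions. The case $m=4$ would make $C$ a book with four pages, which we have excluded. The case $m=2$ gives a plane.

There remains a connected net in $S^2$ with triple vertices and length $L\le4\pi$. One could now consult the classical list of ten nets \cite{H}, \cite{T}; here is a direct argument. The faces are convex polygons with angles $120^\circ$, and a face with $j$ sides has area $2\pi-j\pi/3$. If one face is a lune, its neighbors contain antipodal points and are lunes too, so $C$ is a Y cone.

Suppose there is no lune. A triangular face is regular, with area $\pi$ and perimeter $\pi C_T$. Any other face has area $A\le2\pi/3$. By the isoperimetric inequality its perimeter is at least $\sqrt{A(4\pi-A)}\ge\sqrt5A$. If there were at most two triangles, we would get
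\[
2L\ge2\pi\big(C_T+\sqrt5\big)>8\pi.
\]
So there are at least three. Since $3\pi C_T>4\pi$, two of them share a side, say $v_1v_2v_3$ and $v_1v_2v_4$. The $v_i$ are then the vertices of a regular tetrahedron. The third face at $v_1$ is convex and has sides $v_1v_3$ and $v_1v_4$, so it contains the triangle $v_1v_3v_4$. Having area at most $\pi$, it equals that triangle. The same holds at $v_2$, and $C$ is a T cone.
\end{proof}

\section{Regularity of Strongly Stationary Surfaces}

We use the following three known theorems, stated together.

\medskip\noindent{\bf Regularity near the three cones:} {\it Let $V$ be an integral $2$-varifold in an open subset of a Euclidean space of any dimension, with bounded generalized mean curvature and no boundary. Suppose that one tangent cone of $V$ at $p$ is a plane \cite{Al}, a Y cone \cite{Si2}, or a T cone \cite{CES}, with multiplicity one. Then near $p$, $V$ is a $C^{1,\alpha}$ perturbation of that cone, with multiplicity one.}
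\medskip

The T case is the $\varepsilon$-regularity theorem of \cite{CES} for polyhedral cones lying in a three-dimensional subspace. That paper also restates Simon's theorem for bounded mean curvature. Tangent cones of such a varifold are stationary and integral, so Theorem \ref{class} gives a local result.

\begin{cor}\label{local}
An integral $2$-varifold with bounded mean curvature and no boundary obeys Plateau's laws at each point of its support where the density is less than two.
\end{cor}

\begin{thm}\label{main}
Let $\Sigma$ be strongly stationary with respect to a graph $\Gamma\subset\R^n$ with $\Ct(\Gamma)\le4\pi$. Then $\Sigma$ obeys Plateau's laws at every point of $\Sigma\setminus\Gamma$, unless $\Ct(\Gamma)=4\pi$ and $\Sigma$ lies in two planes through a point or in a book with four pages. If $\Ct(\Gamma)\le2\pi C_T$, then $\Sigma\setminus\Gamma$ has no T point unless $\Sigma$ lies in a T cone. If $\Ct(\Gamma)\le3\pi$, then $\Sigma\setminus\Gamma$ is smooth unless $\Sigma$ lies in a Y cone.
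\end{thm}

\begin{proof}
Let $p\in\Sigma\setminus\Gamma$. Theorem \ref{dens} gives $\Theta_\Sigma(p)\le2$. If the inequality is strict, Corollary \ref{local} applies. Otherwise equality holds in Theorem \ref{dens}. Then $\Sigma$ lies in its tangent cone at $p$, which is described by Theorem \ref{class}. In the same way, a T point when $\Ct(\Gamma)\le2\pi C_T$, or a Y point when $\Ct(\Gamma)\le3\pi$, forces equality in Theorem \ref{dens}.
\end{proof}

Theorems \ref{dens} and \ref{dim} also give information beyond $4\pi$.

\begin{cor}\label{span}
For any graph $\Gamma$, every tangent cone of $\Sigma$ at a point off $\Gamma$ spans at most $\Ct(\Gamma)/\pi$ dimensions.
\end{cor}

The constants $3\pi$ and $2\pi C_T$ are sharp by Examples 1 and 2 of \cite{GY1}. The next two examples concern the remaining constants.

\begin{exa}
Take a book with $m$ distinct pages. In each page, join the same two points of the edge by a circular arc which meets the edge at a small angle $\alpha$. At either vertex, the direction of the edge is a critical point of $\sum\angle(T_\ell,e)$, because the pages balance. It is the minimum, since any minimum lies within $2\alpha$ of it and the sum is convex there. Hence
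\[
\Ct(\Gamma)=2m\alpha+2m(\pi/2-\alpha)=m\pi.
\]
The book can span $m$ dimensions, so Corollary \ref{span} is sharp. The case $m=4$ realizes one exception in Theorem \ref{main}. Two crossing concentric discs of different radii realize the other.
\end{exa}

\begin{exa}
Replace the smaller of these two discs by a small, nearly round piece of a catenoid. The total curvature is as close to $4\pi$ as we please, and the surface in $\R^3$ crosses itself without lying in finitely many planes. Even area minimization does not help in $\R^4$. The holomorphic disc $\{(\zeta^2,\varepsilon\zeta^3):|\zeta|\le1\}$ has a branch point, and its boundary has total curvature
\[
2\pi\sqrt{\frac{16+81\varepsilon^2}{4+9\varepsilon^2}}\longrightarrow4\pi\qquad(\varepsilon\to0).
\]
\end{exa}

\section{Behavior Near the Graph}

Let $q\in\Gamma$, and let $R_1,\dots,R_d$ be the tangent rays of the edges at $q$. As $r\to0$, the surfaces $(\Sigma-q)/r$ have locally bounded mass by \eqref{E}, and locally bounded first variation by \eqref{ss}. By Allard's compactness theorem \cite{Al}, subsequences converge to integral varifolds $C$ with
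\[
|\delta C(X)|\le\sum_\ell\int_{R_\ell}|X^\perp|\,ds.
\]
By \eqref{mono}, $x^\perp=0$ almost everywhere on $C$. The identity \eqref{radial} for $C$ has no boundary term, because radial fields are tangent to the rays. So $C$ is a cone, of density $\Theta_\Sigma(q)$. We call it a tangent cone at $q$.

\begin{thm}\label{finite}
If $\Ct(\Gamma)<4\pi$, then $\Sigma\setminus\Gamma$ has only finitely many T points.
\end{thm}

\begin{proof}
By Theorem \ref{main}, T points do not accumulate off $\Gamma$. Suppose that T points $p_i$ converge to $q=0\in\Gamma$, and put $r_i=|p_i|$. Passing to a subsequence, we may assume that $p_i/r_i\to y$ and that $\Sigma/r_i$ converges to a tangent cone $C$.

Blow up $C$ at $y$ in the same manner. The result is an integral cone which is also invariant under translation along $y$. It is therefore a finite sum of half-planes, and $2\Theta_C(y)$ is an integer.

Let $j\ge0$ be the number of rays $R_\ell$ through $y$, and fix a small $\delta>0$. In $B_{2\delta}(y)$, the graph $\Gamma/r_i$ consists of $j$ arcs. They converge in $C^1$ to a segment of the line $\R y$, and their total curvatures tend to zero. For $0<t\le\delta$, apply Lemma \ref{arc}, with center $p_i/r_i$, to the part of each arc in $B_t(p_i/r_i)$. Both angles $\beta$ tend to zero, so
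\[
\omega_{p_i}\big(\Gamma\cap B_{tr_i}(p_i)\big)\to j\pi.
\]
The second term of $E(p_i,\delta r_i)$ is the average of these quantities with weight $2t\,dt/\delta^2$. Hence for almost every small $\delta$,
\[
E(p_i,\delta r_i)\to2\delta^{-2}\mu_C(B_\delta(y))+j\pi.
\]
By \eqref{E}, the left side lies between $2\pi C_T$ and $\Ct(\Gamma)$. Letting $\delta\to0$, we find
\[
3\pi<2\pi C_T\le2\pi\Theta_C(y)+j\pi\le\Ct(\Gamma)<4\pi.
\]
This is impossible, since the middle term is a multiple of $\pi$.
\end{proof}

De Lellis and Glaudo \cite{DG} have classified the minimizing cones in $\R^3$ which contain a boundary line. Below $4\pi$ a short list holds without minimality and in every codimension.

\begin{prop}\label{bdry}
Suppose $\Ct(\Gamma)<4\pi$, and let $q$ be an interior point of an edge, with tangent line $\ell$. Every nonzero tangent cone $C$ at $q$ has multiplicity one. It is a half-plane bounded by $\ell$, two such half-planes at an angle of at least $120^\circ$, or a plane.
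\end{prop}

\begin{proof}
The sum of $C$ and its reflection through $\ell$ is stationary. So the link $N$ of $C$ is a finite geodesic graph with integer multiplicities, balanced except at the two points $\pm e$ of $\ell$, which we count as vertices. By Theorem \ref{dens}, its length with multiplicity is less than $3\pi$.

Let $N'$ be the closure of a component of $N\setminus\{\pm e\}$. If $N'$ contains neither of $\pm e$, it is a great circle by Theorem \ref{class}. Otherwise we claim that $N'$ lies in a plane through $\ell$, and so is a semicircle from $e$ to $-e$. By Crofton's formula, some admissible $f$ has a zero set $Z$ on $N'$ with at most two points.

Suppose first that $Z$ has two points whose projections to $e^\perp$ have opposite directions. Then $e$ and $Z$ span a plane. If $g$ vanishes on this plane, then $g/f$ is continuous on $N'$, as in Lemma \ref{zeros}, and vanishes at $\pm e$. The maximum principle gives $g=0$ on $N'$, as claimed.

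In all other cases there is a linear function $g$, not identically zero on $N'$, with $g(e)=0$ and $g>0$ on $Z$. The function $g/|f|$ tends to $+\infty$ at $Z$ and vanishes at $\pm e$. By the maximum principle it is positive at all other points of $N'$. Let $h$ be any linear function with $h(e)=0$. Then $h/g$ is constant on the edges ending at $\pm e$, where the Wronskian vanishes. By the maximum principle again, $h/g$ is constant on $N'\setminus\{\pm e\}$. This proves the claim.

The length bound now leaves one great circle, one semicircle, or two semicircles. In the last case the two conormals have a sum of norm at most one, so the angle is at least $120^\circ$.
\end{proof}

\section{Surfaces with Many T Points}

A rectangle which is not a square has a unique shortest network joining its corners, the Steiner tree. If the sides are $2a$ and $2b$, its length is
\[
L=2\max(a,b)+2\sqrt3\min(a,b),
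\]
and its middle segment is parallel to the longer sides. We shall build a thin wire frame whose cross-sections are rectangles with the longer side alternating. Each change will produce a T point. We detect these points by counting complementary regions, an idea used in \cite{Da} and \cite{CL}.

\begin{thm}\label{many}
For every $k$ there are a graph $\Gamma\subset\R^3$ with $\Ct(\Gamma)<4\pi$ and a surface, strongly stationary with respect to $\Gamma$, which has at least $k$ T points.
\end{thm}

\begin{proof}
{\em The graph.} Put $\tau=1/(\sqrt3-1)$ and $\lambda=(k+1)\pi$. For small $\eta>0$ define
\begin{align*}
b(z)&=1+z/\tau,& a(z)&=1&&(-\tau\le z\le0),\\
b(z)&=1-z+\eta\lambda^2z(1-z),& a(z)&=b(z)+\eta\sin\lambda z&&(0\le z\le1).
\end{align*}
Both functions are concave on $[-\tau,1]$, and $a-b$ has alternating signs on $k+1$ consecutive intervals of $(0,1)$. For small $\varepsilon>0$, let $\Omega$ be the convex domain
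\[
\Omega=\{(x,y,z):|x|<\varepsilon a(z),\ |y|<\varepsilon b(z),\ -\tau<z<1\}.
\]
Let $\Gamma$ consist of the four curves $(\pm\varepsilon a(z),\pm\varepsilon b(z),z)$ and the segment joining the two points $(\pm\varepsilon,0,-\tau)$.

\smallskip
{\em Its total curvature.} When $\eta=0$, the vector $(a',b')$ is constant except for a jump of length $2$ at $z=0$. So the four curves, including their corners at $z=0$, contribute at most $8\varepsilon+O(\eta\varepsilon)$.

At the apex $(0,0,1)$, opposite edges make the angle $2\arctan\big(\varepsilon|(a',b')(1)|\big)$. Applying the triangle inequality on $S^2$ to both opposite pairs, we get
\[
\tc\le2\pi-4\sqrt2\,\varepsilon+O(\eta\varepsilon+\varepsilon^3).
\]

At a bottom vertex the tangents are $T_0=(\mp1,0,0)$ and $(0,\pm\sin\delta,\cos\delta)$, where $\tan\delta=(\sqrt3-1)\varepsilon$. Let $e$ be a unit vector and $h=\langle e,T_0\rangle$. Bound the last two angles from below by their chords, projected to the $(x,y)$-plane. The sum of the three angles is then at least
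\[
\frac\pi2-\arcsin h+2\sqrt{h^2+\sin^2\delta}\ \ge\ \frac\pi2+\sqrt3\,\delta-O(\delta^3).
\]
For the last inequality, use $2\sqrt{h^2+\sin^2\delta}\ge|h|+\sqrt3\sin\delta$ when $|h|\le5\sin\delta$, and $\arcsin|h|\le\pi|h|/2$ otherwise. So each bottom vertex has $\tc\le\pi-(3-\sqrt3)\varepsilon+O(\varepsilon^3)$. Altogether,
\[
\Ct(\Gamma)\le4\pi-\big(4\sqrt2-2-2\sqrt3\big)\varepsilon+O(\eta\varepsilon+\varepsilon^3).
\]
Since $4\sqrt2-2-2\sqrt3>0.19$, we may fix $\eta$ so that $\Ct(\Gamma)<4\pi$ for all small $\varepsilon$.

\smallskip
{\em The surface.} The set $\partial\Omega\setminus\Gamma$ has four faces: $F_1,F_2$, where $x=\pm\varepsilon a$, and $F_3,F_4$, where $y=\pm\varepsilon b$. A {\em partition} is a function $u:\Omega\to\{1,2,3,4\}$ of bounded variation. Its {\em interface} $\Sigma(u)$ is its jump set, together with the part of each $F_j$ where the trace of $u$ is not $j$.

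Call $u$ {\em symmetric} if reflection in $x=0$ exchanges regions $1,2$ and preserves regions $3,4$, while reflection in $y=0$ exchanges $3,4$ and preserves $1,2$. By compactness and lower semicontinuity in $BV$, some symmetric partition $u$ has least interface area among symmetric partitions. Let $\Sigma$ be its interface, with multiplicity one.

To see that $\Sigma$ is strongly stationary, identify the labels with the elements of $G=\Z_2\times\Z_2$, and give each nonzero element norm one. Then $S=\partial(u[\Omega])-\sum_jj[F_j]$ is a flat chain over $G$ \cite{F}, with mass $\Area(\Sigma)$. Its boundary $B$ is carried by $\Gamma$ and does not depend on $u$. As $\Omega$ is convex, every chain of finite mass in $\overline\Omega$ with boundary $B$ arises from exactly one partition. This correspondence respects the reflections, because every permutation of $G$ is affine.

Let $\phi_t$ be the flow of a field $X$ which is equivariant under both reflections. Add to $\phi_{t\#}S$ the chain swept out by $B$, and apply the nearest-point projection to $\overline\Omega$. This gives a symmetric competitor, so
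\[
\Area(\Sigma)\le\Area(\phi_t\Sigma)+\Area\big(\phi([0,t]\times\Gamma)\big).
\]
Applying this to $\pm X$ yields $|\delta\Sigma(X)|\le\int_\Gamma|X^\perp|\,ds$. Averaging over the reflections extends the inequality to all $X$.

\smallskip
{\em Its cross-sections.} Consider a partition of a rectangle with the same boundary labels. The boundary of the union of regions $1$ and $3$ contains a path joining two opposite corners. That of regions $1$ and $4$ contains a path joining the other two. These paths meet, so the interface contains a connected set through all four corners. Its length is therefore at least the Steiner length. For a non-square rectangle, equality holds only for the partition cut out by the Steiner tree.

By the coarea formula,
\[
\sigma(J)=\Area\big(\Sigma\cap\{z\in J\}\big)-\varepsilon\int_JL(z)\,dz
\]
is a nonnegative measure on $[-\tau,1]$. Compare $u$ with the symmetric partition which uses the Steiner tree at every height. The sheets of its interface are within an angle $O(\varepsilon)$ of vertical, except for $k$ horizontal pieces of area $O(\varepsilon^2)$. Hence $\sigma$ has total mass $O(\varepsilon^2)$.

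Fix a compact interval $J\subset(0,1)$, of positive length, on which $a\ne b$. It contains an interval $(z_\varepsilon-\varepsilon,z_\varepsilon+\varepsilon)$ of $\sigma$-measure $O(\varepsilon^3)$. Dilate by $1/\varepsilon$ about $P_J=(0,0,z_\varepsilon)$. Along a subsequence of any sequence $\varepsilon\to0$, we have $z_\varepsilon\to z_0$, and the dilated partitions converge in $L^1$ to a partition of the product of a rectangle with $(-1,1)$. The interface areas converge to $2L(z_0)$. By lower semicontinuity and the slice inequality, the limit is the product of the Steiner partition with $(-1,1)$. No area is lost, so the area measures converge as well.

Near the origin the limiting interface is a flat disc. It separates regions $3$ and $4$ if $a>b$ on $J$, and regions $1$ and $2$ if $a<b$. By Allard's theorem \cite{Al}, for small $\varepsilon$ the surface $\Sigma$ is near $P_J$ a smooth disc separating the same two regions.

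\smallskip
{\em The T points.} On the part of the $z$-axis inside $\Omega$, let $I$ be the set of points in the support of region $1$, and $I'$ the set of points in the support of region $3$. By symmetry, points of $I$ also lie in the support of region $2$, and points of $I'$ in that of region $4$. The sets $I$ and $I'$ are relatively closed and cover this part of the axis.

Choose one interval $J$ in each of the $k+1$ intervals where $a-b$ has constant sign. For small $\varepsilon$, the points $P_J$ lie alternately in $I'\setminus I$ and $I\setminus I'$. So strictly between any two consecutive ones there is a point of $I\cap I'$. All four regions meet every neighborhood of such a point. By Theorem \ref{main}, $\Sigma$ obeys Plateau's laws there. A plane or a Y cone has at most three complementary components, and $u$ is locally constant off $\Sigma$. So the point is a T point.
\end{proof}

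\section{Curved Ambient Spaces}\label{riem}

Let $M^n$ be strongly convex: any two points are joined by a unique minimizing geodesic, which depends smoothly on them. Suppose its sectional curvatures are at most a constant $K$. The definitions of $\Ct(\Gamma)$ and of strong stationarity carry over to $M$. If $K>0$, we assume that $\Sigma\cup\Gamma$ has diameter at most $\pi/(2\sqrt K)$.

Let $\sn$ solve $\sn''+K\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. For $p\notin\Gamma$ and $\rho={\rm dist}(p,\cdot)$, put
\[
d\widehat\omega=\frac{\sqrt{1-\rho'^2}}{\sn\rho}\,ds,\qquad
\widehat A_p=\int_\Gamma\Big(\int_0^\rho\sn t\,dt\Big)d\widehat\omega.
\]
Thus $\widehat A_p$ is the area of the cone from $p$ over $\Gamma$ in the constant curvature metric used in \cite{CG}, \cite{GY1} and \cite{GPPS}. The estimate below extends theirs to varifolds.

\begin{thm}
Let $\Sigma\subset M$ be strongly stationary with respect to $\Gamma$, and let $p\in\Sigma\setminus\Gamma$. Then
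\[
2\pi\Theta_\Sigma(p)\le\Ct(\Gamma)+K\widehat A_p.
\]
If the right side is less than $4\pi$, then $\Sigma$ obeys Plateau's laws at $p$. If it is less than $2\pi C_T$, then $p$ is not a T point. If it is less than $3\pi$, then $p$ is a regular point.
\end{thm}

\begin{proof}
With $g$ the metric of $M$, the Hessian comparison theorem gives
\[
\nabla^2\rho\ge\frac{\sn'\rho}{\sn\rho}\,(g-d\rho\otimes d\rho).
\]
By our assumption, $\sn'\rho\ge0$ on $\Sigma$. Hence
\[
\dv_\Sigma\frac{\nabla\rho}{\sn\rho}\ge\frac{2\sn'\rho}{\sn^2\rho}\,|(\nabla\rho)^\perp|^2\ge0,
\qquad
\dv_\Sigma(\sn\rho\,\nabla\rho)\ge2\sn'\rho.
\]
Use $X=\sn\rho\,\nabla\rho/\sn^2(\max(\rho,t))$ in \eqref{ss}, and let $t\to0$. This gives $2\pi\Theta_\Sigma(p)\le\widehat\omega(\Gamma)$.

Along an edge we have
\[
\rho''\ge\frac{\sn'\rho}{\sn\rho}(1-\rho'^2)-|\vec k|\sqrt{1-\rho'^2}.
\]
The proof of Lemma \ref{arc}, summed over the edges, therefore gives $\int_\Gamma\sn'\rho\,d\widehat\omega\le\Ct(\Gamma)$. Since $1-\sn'\rho=K\int_0^\rho\sn t\,dt$, the density estimate follows.

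Finally, embed a neighborhood of $p$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature near $p$, and Corollary \ref{local} applies. The last two assertions follow from the values of $C_T$ and $C_Y$.
\end{proof}

\end{document}
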